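\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\let\vp\varphi
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title[Collapse of viscous self-attracting fluids]{Finite-time collapse and nonexistence of global weak solutions for chemotaxis and self-gravitating Navier--Stokes equations with constant viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The three-dimensional compressible Navier--Stokes equations with constant viscosities are coupled to a reaction-diffusion equation for a chemoattractant. For every adiabatic exponent $1\le\gamma<4/3$ and every smooth bounded domain, smooth solutions without vacuum are constructed whose density blows up in finite time at a prescribed point, with an explicit self-similar profile. No symmetry is imposed, and the data are arbitrary outside a small ball. For $6/5<\gamma<4/3$, these data admit no global finite energy weak solution. The same construction yields gravitational collapse for the Navier--Stokes--Poisson equations on the torus. The proof is based on an energy estimate weighted by the remaining lifetime of the particles in a pressureless collapse.
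\end{abstract}

\maketitle

\section{Introduction}

Endothelial cells secrete a growth factor, move up its gradient, and gather in the cords and nodes of a primitive vascular network \cite{SAG03}. In hydrodynamic models of this process, the attraction competes with a pressure $p(\rho)=\rho^\gamma$ that resists crowding. Huo and J\"ungel \cite{HuJu23} proved that finite energy weak solutions exist for all times if $\gamma>8/5$, and they discussed how far this bound might be lowered. We show that it cannot be lowered below $4/3$. For every $\gamma<4/3$, the attraction can overcome pressure, viscosity, and drag in finite time.

The cell density $\rho$, the velocity $v$, and the signal concentration $c$ solve
\begin{align}
 &\pa_t\rho+\diver(\rho v)=0, \label{1.mass}\\
 &\pa_t(\rho v)+\diver(\rho v\otimes v)+\na p(\rho)=Lv+\rho\na c-\kappa\rho v, \label{1.mom}\\
 &\tau\pa_t c=\Delta c-\alpha c+\rho-\rho_*\quad\mbox{in }\Omega,\ t>0, \label{1.chem}
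\end{align}
with initial data $(\rho^0,v^0,c^0)$. Here $Lv=\mu\Delta v+(\lambda+\mu)\na\diver v$ with constants $\mu>0$ and $\lambda+\mu\ge0$, and $\kappa\ge0$ is the drag coefficient. We consider two settings.
\begin{itemize}
\item[(I)] $\Omega\subset\R^3$ is a smooth bounded domain, $\tau=\alpha=1$, $\rho_*=0$, and $v=0$, $\pa_\nu c=0$ on $\pa\Omega$. This is the problem of \cite{HuJu23}.
\item[(II)] $\Omega$ is the three-dimensional torus. Either $\alpha=1$, $\rho_*=0$, and $\tau\in\{0,1\}$; or $\tau=\alpha=0$, $\rho_*$ is the mean of $\rho$, and $c$ has mean zero. The latter case is the Navier--Stokes--Poisson system of a self-gravitating gas. On the torus we also allow $\mu=\lambda=0$.
\end{itemize}
If $\tau=0$, no datum $c^0$ is prescribed. We call initial data \emph{admissible} if they belong to $C^\infty(\overline\Omega)$, satisfy $\rho^0>0$, and, in setting (I), fulfill the compatibility conditions of all orders. The constant states $\rho^0=c^0>0$, $v^0=0$ are examples.

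The exponent $4/3$ is suggested by the free energy of setting (I),
$$
 E(\rho,v,c)=\int_\Omega\Big(\psi(\rho)+\frac12\rho|v|^2+\frac12(|\na c|^2+c^2)-\rho c\Big)dx,\qquad \psi(\rho)=\frac{\rho^\gamma}{\gamma-1},\quad\gamma>1.
$$
When a fixed mass is confined to a ball of radius $R$, the internal energy grows like $R^{-3(\gamma-1)}$ and the attraction like $R^{-1}$. Hence $E$ is unbounded from below if $\gamma<4/3$. This does not by itself imply blow-up. For a Newtonian gas in $\R^3$ without drag, the virial identity reads
$$
 \frac12\frac{d^2}{dt^2}\int\rho|x|^2dx=E+\frac12\int\rho|v|^2dx-(4-3\gamma)\int\psi(\rho)dx,
$$
where $E$ is the corresponding total energy, and the kinetic energy has the wrong sign for a concavity argument.

We start instead from an explicit collapse without pressure. Fix an integer $n\ge1$ with
\begin{equation}\label{1.beta}
 \beta:=\frac23+\frac1{2n}<2-\gamma .
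\end{equation}
Such an integer exists exactly if $\gamma<4/3$. For $x\in\R^3$ and $t\le0$, let $\Theta=\Theta(x,t)\ge|t|$ be the solution of
\begin{equation}\label{1.Theta}
 \Theta^{4n/3}(\Theta-|t|)=|x|^{2n}.
\end{equation}
It is comparable to $|t|+|x|^{1/\beta}$. With $\Theta_1=\Theta+\frac{4n}3(\Theta-|t|)$, we define
\begin{equation}\label{1.prof}
 \bar\rho=\frac{2}{3\Theta\Theta_1},\qquad \bar v=-\frac{2x}{3\Theta},\qquad \na\bar c=-\frac{2x}{9\Theta^2},
\end{equation}
where $\bar c$ vanishes at infinity. The particle that is located at $x$ at time $t$ reaches the origin after the time $\Theta(x,t)$. Our main result says that the full system has solutions which follow this profile.

\begin{theorem}[Finite-time collapse]\label{thm.col}
Let $1\le\gamma<4/3$, let $n$ satisfy \eqref{1.beta}, and consider setting {\rm(I)} or {\rm(II)}. Let $x_0\in\Omega$ and let $(\rho^\flat,v^\flat,c^\flat)$ be any admissible data. There exists $\delta>0$ with the following property. For all sufficiently small $r>0$, and then all sufficiently small $T>0$, there are admissible data which equal $(\rho^\flat,v^\flat,c^\flat)$ outside $B_{4r}(x_0)$ and satisfy
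$$
 \|\rho^0-\rho^\flat\|_{L^1(\Omega)}\le Cr^{3-2/\beta},
$$
whose smooth solution exists on $[0,T)$ and satisfies
\begin{equation}\label{1.asymp}
 |\log(\rho/\bar\rho)|\le\Theta^\delta,\qquad |v-\bar v|\le\Theta^{\beta-1+\delta}\quad\mbox{in }B_{3r}(x_0)\times[0,T).
\end{equation}
Here $\Theta$, $\bar\rho$, $\bar v$ are evaluated at $(x-x_0,t-T)$. Outside $B_r(x_0)$, the solution and all its spatial derivatives stay bounded. In particular, $x_0$ is the only blow-up point, and
$$
 \rho(x_0,t)\sim\frac{2}{3(T-t)^2}\quad\mbox{as }t\to T,\qquad
 \rho(x,T)\sim\frac{2}{4n+3}|x-x_0|^{-12n/(4n+3)}\quad\mbox{as }x\to x_0.
$$
\end{theorem}

Since $3-2/\beta>0$, the collapse can be triggered by changing an arbitrarily small amount of mass, and the total mass may be arbitrarily small. The exponent $12n/(4n+3)$ tends to $3$ as $n\to\infty$. Thus, for every $s>1$, there are solutions whose $L^s(\Omega)$ norm of the density blows up.

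This singularity also ends the life of weak solutions. We consider $\gamma>6/5$, so that $\int_\Omega\rho c\,dx$ is finite for $\rho\in L^\gamma(\Omega)$ and $c\in H^1(\Omega)$.

\begin{definition}[Finite energy weak solution]\label{def.weak}
In setting {\rm(I)}, a triple $(\rho,v,c)$ is a {\em finite energy weak solution} on $(0,T)$ if
\begin{itemize}
\item $0\le\rho\in L^\infty(0,T;L^\gamma(\Omega))$, $\sqrt\rho\,v\in L^\infty(0,T;L^2(\Omega))$, $v\in L^2(0,T;H_0^1(\Omega))$, and $c\in L^\infty(0,T;H^1(\Omega))\cap H^1(0,T;L^2(\Omega))$;
\item equations \eqref{1.mass}--\eqref{1.chem} and the initial conditions hold weakly, with test functions in \eqref{1.mass} and \eqref{1.chem} that need not vanish on $\pa\Omega$, and the force $\rho\na c$ acts on a test function $\phi$ by
$$
 F(c;\phi)=\int_\Omega\Big((\pa_tc+c)\na c\cdot\phi+\na c\otimes\na c:\na\phi-\frac12|\na c|^2\diver\phi\Big)dx;
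$$
\item for a.e.\ $t\in(0,T)$,
$$
 E(t)+\int_0^t\!\!\int_\Omega\big(\mu|\na v|^2+(\lambda+\mu)|\diver v|^2+\kappa\rho|v|^2+|\pa_sc|^2\big)dxds\le E(0).
$$
\end{itemize}
\end{definition}

The form $F$ results from inserting \eqref{1.chem} into $\rho\na c$, as in \cite{HuJu23}. It agrees with $\int_\Omega\rho\na c\cdot\phi\,dx$ in the range of $\gamma$ treated there, and it remains meaningful for smaller $\gamma$.

\begin{theorem}[Nonexistence of global weak solutions]\label{thm.non}
Let $6/5<\gamma<4/3$ and consider setting {\rm(I)}. For the data of Theorem \ref{thm.col}, there is no finite energy weak solution on $(0,T)$, and hence no global one.
\end{theorem}

The idea of the proof of Theorem \ref{thm.col} is as follows. The profile varies on the time scale $\Theta$ and the length scale $\ell=\Theta^\beta$. On these scales, pressure, viscosity, drag, and the time derivative of the signal have the relative sizes
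$$
 \Theta^{2(2-\gamma-\beta)},\qquad\Theta^{3-2\beta},\qquad\Theta,\qquad\Theta^{2\beta-1},
$$
which all vanish at the singularity. The difficulties are that pressure and viscosity contain the highest derivatives and that the profile is unstable. The key observation is that, along particle paths, $\ell$ shrinks at the rate $\beta/\Theta$, while the flow compresses no direction faster than $2/(3\Theta)$. Therefore the weighted derivative $\ell^k\na^k$ of a perturbation is damped at the rate $k/(2n\Theta)$, everywhere and without any symmetry. For large $k$, this beats the attraction. It shows that the linearized flow has only finitely many unstable directions, and it provides a nonlinear estimate without loss of derivatives. The unstable directions are then removed by Brouwer's theorem.

We now compare with earlier work. Global weak solutions of (I) were obtained for $\gamma>3$ in \cite{AiAl16} and for $\gamma>8/5$ in \cite{HuJu23}. J\"ungel and Philipp \cite{JuPh26} reached $\gamma>4/3$ for a density-dependent viscosity on the torus. For self-gravitating fluids, see \cite{DFPS04}. Without attraction, the bound $\gamma>3/2$ of \cite{FNP01} was recently lowered to $\gamma>4/3$ on the torus \cite{HPZ26} and to $\gamma>9/8$ in $\R^3$ \cite{LiZh26}. The latter range contains that of Theorem \ref{thm.non}. For parabolic--parabolic Keller--Segel equations, which have no inertia, radial blow-up was proved in \cite{CiSt12,Win13}. Blow-up for a Keller--Segel equation in an incompressible fluid was shown in \cite{LiZh24}.

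Pressureless collapse is classical in astrophysics; see \cite{Pen69}. The work closest to ours is that of Guo, Had\v{z}i\'c, and Jang \cite{GHJ21a}. We take from it the idea that the pressure is negligible for $\gamma<4/3$ if the pressureless solution is flat enough at its center. Their solutions, like the self-similar ones of \cite{GHJ21b,GHJS22}, are radial and inviscid, and the potential is elliptic. Smooth implosions of a viscous gas without attraction were constructed by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS22}; see also \cite{BCG25} and, for nonradial data, \cite{CGSS23}. These implosions have bounded kinetic and internal energy, so they do not obstruct weak solutions. From \cite{MRRS22} we take the scheme of combining a finite-codimensional linear estimate with a high-order energy estimate and a topological argument, the last of which goes back to works such as \cite{MeZa97}. To our knowledge, Theorem \ref{thm.col} is the first collapse driven by self-attraction in a three-dimensional fluid with constant viscosities.

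Section \ref{sec.lin} treats the profile and its linearization. Theorem \ref{thm.col} is proved in Section \ref{sec.col} and Theorem \ref{thm.non} in Section \ref{sec.non}. Appendix \ref{sec.aux} collects the local existence theory and some elementary inequalities.

\section{The pressureless collapse and its linearization}\label{sec.lin}

In Sections \ref{sec.lin} and \ref{sec.col}, we translate the singularity to $(x,t)=(0,0)$ and write
$$
 \delta_0=2-\gamma-\beta\in(0,\tfrac13),\qquad\ell=\Theta^\beta,\qquad d\omega=\ell^{-3}dx,\qquad\bar q=\log\bar\rho,\qquad\bar D_t=\pa_t+\bar v\cdot\na.
$$
The constants $C$ depend only on $n$ and the coefficients of the equations. It is important that they do not depend on the order of differentiation $k$. Constants that do are denoted by $C_k$.

\subsection{The profile}

By the implicit function theorem, $\Theta$ is smooth for $t\le0$ and $(x,t)\ne(0,0)$. It satisfies $\Theta(s^\beta x,st)=s\Theta(x,t)$ for $s>0$. Any function $f$ that is smooth on the same set and satisfies $f(s^\beta x,st)=s^bf(x,t)$ obeys
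\begin{equation}\label{2.sym}
 |\pa_t^i\na^jf|\le C_{ij}\Theta^{b-i}\ell^{-j}.
\end{equation}
This applies to $\Theta$, $\bar\rho$, $\na\bar q$, $\bar v$, $\bar c$ with $b=1$, $-2$, $-\beta$, $\beta-1$, $2\beta-2$, respectively. Moreover, $\bar\rho$ is comparable to $\Theta^{-2}$, and $\ell$ is comparable to $|x|+|t|^\beta$.

\begin{lemma}\label{lem.prof}
The profile \eqref{1.prof} solves $\bar D_t\bar q+\diver\bar v=0$, $\bar D_t\bar v=\na\bar c$, and $-\Delta\bar c=\bar\rho$. The matrix $\na\bar v$ is symmetric, and
\begin{equation}\label{2.key}
 \bar D_t\Theta=-1,\qquad-1\le\pa_t\Theta\le0,\qquad\na\bar v\ge-\frac{2}{3\Theta}\,\mathbb I .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{1.Theta} gives
$$
 \pa_t\Theta=-\frac{\Theta}{\Theta_1},\qquad x\cdot\na\Theta=\frac{3\Theta(\Theta_1-\Theta)}{2\Theta_1}\ge0 .
$$
Hence $\bar D_t\Theta=\bar D_t\Theta_1=-1$. Since $\Theta$ is radial, $\na\bar v=-\frac23(\Theta^{-1}\mathbb I-\Theta^{-2}x\otimes\na\Theta)$ is symmetric and satisfies \eqref{2.key}. Its trace is $-1/\Theta-1/\Theta_1=-\bar D_t\bar q$. Finally, $\bar D_t\bar v=-\frac23(\bar v/\Theta+x/\Theta^2)=\na\bar c$ and $-\Delta\bar c=\frac29(3\Theta^{-2}-2\Theta^{-3}x\cdot\na\Theta)=\bar\rho$.
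\end{proof}

\subsection{Damping of high derivatives}

Let $(\vp,u,z)$ be a perturbation of $(\bar q,\bar v,\bar c)$. We measure its derivatives by the scale-invariant quantities
$$
 \Phi_j=\ell^j|\na^j\vp|,\qquad U_j=\Theta\ell^{j-1}|\na^ju|,\qquad Z_j=\Theta^2\ell^{j-2}|\na^jz|,
$$
where $|\cdot|$ is the Euclidean norm of the full tensor of derivatives. At level $k$, the top-order quantities are $\Phi_k$, $U_{k+1}$, $Z_{k+2}$, and the lower-order ones are collected in
$$
 R_k=\sum_{j=0}^{k-1}\Phi_j+\sum_{j=0}^kU_j+\sum_{j=1}^{k+1}Z_j .
$$
A \emph{weight} is a smooth function $G=G(\Theta)>0$ with $|\Theta G'(\Theta)|\le2G(\Theta)$. By \eqref{2.sym}, we have for $f\ge0$
\begin{equation}\label{2.weight}
 \frac d{dt}\int Gf\,d\omega\le\int G\big(\bar D_tf+C\Theta^{-1}f\big)d\omega .
\end{equation}
The pressureless system, linearized at the profile, is
\begin{equation}\label{2.lin}
 \bar D_t\vp+\diver u+u\cdot\na\bar q=0,\qquad\bar D_tu+u\cdot\na\bar v=\na z,
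\end{equation}
together with $\na z=\na\Gamma*(\bar\rho\vp)$, where $\Gamma(x)=1/(4\pi|x|)$.

\begin{lemma}\label{lem.damp}
{\rm(i)} Solutions of \eqref{2.lin} satisfy
\begin{equation}\label{2.damp}
 \Theta\bar D_t(\Phi_k^2+U_{k+1}^2)\le-\Big(\frac kn-C\Big)(\Phi_k^2+U_{k+1}^2)+Z_{k+2}^2+C_kR_k^2 .
\end{equation}
{\rm(ii)} Let $\tau\pa_tz-\Delta z=b$, let $G$ be a weight, and let $j\ge\tau$. If $z$ has compact support, or if $\tau=0$, then
\begin{equation}\label{2.sig}
 \tau\frac d{dt}\int\frac G\Theta\ell^2Z_{j+1}^2d\omega+\int\frac G\Theta Z_{j+2}^2d\omega
 \le\int\frac G\Theta\Big(C\big(\Theta^2\ell^j|\na^jb|\big)^2+C_jZ_{j+1}^2\Big)d\omega .
\end{equation}
\end{lemma}

\begin{proof}
(i) The commutator of $\na^k$ with $\bar v\cdot\na$ contains $k$ terms in which $\na\bar v$ acts on one index of $\na^k\vp$. By \eqref{2.key}, they contribute at most $\frac{4k}{3\Theta}|\na^k\vp|^2$ to $\bar D_t|\na^k\vp|^2$. On the other hand, $\bar D_t\ell^{2k}=-2k\beta\ell^{2k}/\Theta$, and $2k\beta-4k/3=k/n$. The remaining terms of the commutator and $\na^k(u\cdot\na\bar q)$ are of lower order. Thus \eqref{2.sym} gives
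$$
 \Theta\bar D_t\Phi_k^2\le-\frac kn\Phi_k^2+C\Phi_kU_{k+1}+C_k\Phi_kR_k .
$$
In the same way, since $\na^{k+1}(u\cdot\na\bar v)$ contains only one term of top order,
$$
 \Theta\bar D_tU_{k+1}^2\le-\Big(\frac kn-C\Big)U_{k+1}^2+2U_{k+1}Z_{k+2}+C_kU_{k+1}R_k .
$$
Young's inequality yields \eqref{2.damp}.

(ii) Let $g=\Theta^3\ell^{2j-3}G$. We apply $\na^{j+1}$ to the equation, multiply by $2g\na^{j+1}z$, and integrate by parts once in the terms containing $\Delta z$ and $b$. We have $|\na g|\le C_jg/\ell$ and $|\na^j\Delta z|\le\sqrt3|\na^{j+2}z|$. If $j\ge1$, then $g$ is an increasing function of $\Theta$, so that $\pa_tg\le0$. Young's inequality gives \eqref{2.sig}. If $\tau=0$, we first multiply $g$ by the square of a cutoff at radius $R$, whose gradient is bounded by $C/\ell$, and let $R\to\infty$.
\end{proof}

\subsection{The unstable directions}

Let $k_0\ge2$ be a large integer. For $w=(\vp,u)$ and $t<0$, set
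$$
 \|w\|_t^2=\int_{\R^3}\Theta^{-2}\Big(\sum_{j\le k_0}\Phi_j^2+\sum_{j\le k_0+1}U_j^2\Big)d\omega,
$$
with all weights evaluated at time $t$. These norms are equivalent for $-1\le t\le-1/2$. Let $H$ be the Hilbert space with the norm $\|\cdot\|=\|\cdot\|_{-1}$. The space $C_0^\infty(\R^3)$ is dense in $H$. The dilation
$$
 \mathcal R_s(\vp,u)(x)=\big(\vp(s^\beta x),s^{1-\beta}u(s^\beta x)\big)
$$
satisfies $\|\mathcal R_sw\|=s\|w\|_{-s}$.

\begin{lemma}\label{lem.lin}
Let $k_0$ be sufficiently large. The linearized system with data at $t=-1$ has a strongly continuous solution operator $P(t):H\to H$, $-1\le t\le-1/2$. For $\frac12\le s\le1$, set $A(s)=s^{-\delta}\mathcal R_sP(-s)$, and let $A=A(\frac12)$. There exist $\delta\in(0,\delta_0)$, $\vartheta<1$, and a finite-rank projection $\Pi$ commuting with $A$ such that $A$ is invertible on $\Pi H$ and
\begin{equation}\label{2.hyp}
 \|A^j(1-\Pi)\|+\|A^{-j}\Pi\|\le C_A\vartheta^j\quad\mbox{for all }j\ge0 .
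\end{equation}
Moreover, there is a subspace $\mathcal V\subset C_0^\infty(\R^3)$ which $\Pi$ maps bijectively onto $\Pi H$.
\end{lemma}

\begin{proof}
{\em Step 1: Solution operator.}
Sobolev's inequality on balls of radius comparable to $\ell$ gives $|\vp|\le C_{k_0}\Theta\|w\|_t$. Hence $\bar\rho|\vp|\le C_{k_0}\Theta^{-1}\|w\|_t$, and \eqref{a.conv} shows that $Z_1\le C_{k_0}\Theta\|w\|_t$. We apply \eqref{2.sig} with $\tau=0$, $G=\Theta^{-2}$, and $j=0,\ldots,k_0$ in turn. This yields
\begin{equation}\label{2.Z}
 \int\Theta^{-3}Z_{j+2}^2d\omega\le C_{k_0}\int\Theta^{-3}\Big(Z_1^2+\sum_{i\le j}\Phi_i^2\Big)d\omega,
\end{equation}
and the right-hand side is bounded by a multiple of $\|w\|^2$, because $\int\Theta^{-1}d\omega<\infty$. Consequently, all terms of \eqref{2.lin} other than $\bar D_tw$ define a bounded operator on $H$. By \eqref{2.sym}, the transport along $\bar v$ is a strongly continuous evolution on $H$. Duhamel's formula gives existence and uniqueness.

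{\em Step 2: Essential norm.}
Let $k=k_0$. We combine \eqref{2.weight}, \eqref{2.damp}, and \eqref{2.sig} with $G=\Theta^{-2}$ and $b=\bar\rho\vp$, noting that $\Theta^2\ell^k|\na^kb|\le C\Phi_k+C_kR_k$. If $k/n$ is larger than the resulting constant $C$, the top-order terms have a good sign. The time derivatives of the lower-order parts of the norm involve only $R_k$. Therefore $w(t)=P(t)w^0$ satisfies
\begin{equation}\label{2.LY}
 \|w(-\tfrac12)\|_{-1/2}^2\le\|w^0\|^2+C_k\int_{-1}^{-1/2}\!\!\int\Theta^{-3}R_k^2\,d\omega dt,
\end{equation}
first for smooth data and then, by density, for all $w^0\in H$.

Let $w^0_i\rightharpoonup0$ weakly in $H$ with $\|w_i^0\|\le1$. Then $w_i(t)\rightharpoonup0$ for each $t$, and we claim that the inner integral in \eqref{2.LY} tends to zero. For the terms $\Phi_j$ and $U_j$, this follows from Rellich's theorem, since the additional factor $\Theta^{-1}$ vanishes at infinity. For $Z_1$, it follows by dominated convergence from the pointwise bounds of Step 1. For the other $Z_j$, it then follows from \eqref{2.Z}. Thus $S=\mathcal R_{1/2}P(-\frac12)$ satisfies $\limsup_i\|Sw_i^0\|\le\frac12$.

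{\em Step 3: Spectral decomposition.}
Let $P_N$ be orthogonal projections of finite rank increasing to the identity. Unit vectors in the ranges of $1-P_N$ converge weakly to zero, so $\limsup_N\|S(1-P_N)\|\le\frac12$. Hence the spectrum of $S$ outside the closed disc of radius $\frac12$ consists of isolated eigenvalues of finite multiplicity. We choose $\delta\in(0,\delta_0)$ such that the circle of radius $2^{-\delta}$ avoids the spectrum, and we let $\Pi$ be the spectral projection for its exterior. Then $A=2^\delta S$ satisfies \eqref{2.hyp}. Since $\Pi C_0^\infty(\R^3)$ is dense in the finite-dimensional space $\Pi H$, it equals $\Pi H$. This gives $\mathcal V$.
\end{proof}

\section{Finite-time collapse}\label{sec.col}

We prove Theorem \ref{thm.col} on the time interval $[-T,0)$. The parameters are chosen in the following order. First come $k_0$, $\delta$, $\mathcal V$ from Lemma \ref{lem.lin}. Then an integer $k\ge k_0+5$ and a radius $r$ are fixed in Lemma \ref{lem.en}. Finally, we choose $R$, $\eps$, and $T$ in Section \ref{sec.end}. The constants implied in $\lesssim$ and $O(\cdot)$ may depend on $k$, $r$, $\mathcal V$, and $(\rho^\flat,v^\flat,c^\flat)$, but on nothing chosen later. We write $o(1)$ for quantities that vanish as $T\to0$, uniformly in all remaining variables. We take $r$ and $T$ so small that $\Theta\le1$ on $B_{4r}\times[-T,0)$.

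\subsection{Initial data and bootstrap assumption}

Let $0\le\chi_0\le1$ be a smooth cutoff that equals one on $B_{3r}$ and is supported in $B_{4r}$. For $a=(a_1,a_2)\in\mathcal V$ with $\|a\|\le1$, we prescribe at time $-T$
\begin{align*}
 \log\rho^0&=\chi_0\bar q+(1-\chi_0)\log\rho^\flat+T^\delta a_1(x/T^\beta),\\
 v^0&=\chi_0\bar v+(1-\chi_0)v^\flat+T^{\delta+\beta-1}a_2(x/T^\beta),\\
 c^0&=\chi_0\bar c+(1-\chi_0)c^\flat\quad\mbox{(if $\tau=1$)}.
\end{align*}
For small $T$, the terms containing $a$ are supported in $B_{r/2}$. The data are admissible. Outside $B_{r/2}$, all their derivatives are bounded uniformly in $T$. In $B_{4r}$, we have $\rho^0\le C(|x|^{-2/\beta}+\rho^\flat)$, which gives the $L^1(\Omega)$ bound in Theorem \ref{thm.col}.

Let $(\rho,v,c)$ be the maximal smooth solution (see Appendix \ref{sec.aux}), and let $q=\log\rho$ and $D_t=\pa_t+v\cdot\na$. In $B_{3r}$, the perturbation $(\vp,u,z)=(q-\bar q,v-\bar v,c-\bar c)$ solves
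\begin{align}
 &D_t\vp+\diver u+u\cdot\na\bar q=0,\label{3.phi}\\
 &D_tu+u\cdot\na\bar v=\na z+Q,&&Q=-p'(\rho)\na q+\rho^{-1}Lv-\kappa v,\label{3.u}\\
 &\tau\pa_tz-\Delta z+\alpha z=\bar\rho(e^\vp-1)+f,&&f=-\tau\pa_t\bar c-\alpha\bar c-\rho_*.\label{3.z}
\end{align}
Since $2\beta-1>\delta_0$, we have $|\na^jf|\lesssim\Theta^{\delta_0-2}\ell^{-j}$ for $j\le k$. We introduce
$$
 N(t)=\sup_{B_{3r}\times[-T,t]}\Theta^{-\delta}\sum_{j\le k-2}(\Phi_j+U_j),\qquad
 M(t)=\sup_{B_{3r}\times[-T,t]}\Theta^{-\delta}(\Phi_0+U_0).
$$
In Lemmas \ref{lem.out}--\ref{lem.step}, we assume that $T$ is small, that the solution exists up to some time $t_*<0$, and that
\begin{equation}\label{3.boot}
 N(t_*)\le1 .
\end{equation}
All estimates are uniform in $a$ and $t_*$.

\subsection{Estimates away from the singularity}

\begin{lemma}\label{lem.out}
Each spatial derivative of $(q,v,c)$ is $O(1)$ on $(\Omega\setminus B_r)\times[-T,t_*]$. In particular, $\Phi_j+U_j=O(T)$ for $r\le|x|\le3r$ and each $j$.
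\end{lemma}

\begin{proof}
{\em Step 1: An annulus.}
By \eqref{3.boot}, $q$ and $v$ are bounded in $C^4$ on $\{r/2<|x|<3r\}$. The total mass is bounded, and therefore so is $\|c(t)\|_{L^1(\Omega)}$. Let $K$ be a bound for $|v|+p'(\rho)^{1/2}$ on this annulus, let $KT<r/8$, and set
$$
 d(x,t)=\operatorname{dist}\big(x,\{r\le|y|\le2r\}\big)+K(t+T).
$$
Choose $r/4>d_3>d_4>\cdots>r/8$. We show by induction that, on $\{d<d_j\}$, the functions $q$ and $v$ are bounded in $L^\infty_tH^j_x$ and $\mu v$ is bounded in $L^2_tH_x^{j+1}$. This holds for $j=3$.

Assume it for $j$. Interior regularity for \eqref{1.chem} bounds $\na c$ in $L^2_tH^{j+1}_x$ on a slightly smaller set. Let $\eta=\eta(d)$ be a nonincreasing cutoff supported in that set and equal to one on $\{d<d_{j+1}\}$. We apply $\na^{j+1}$ to the equations for $q$ and $v$ and test with $\eta^2p'(\rho)\na^{j+1}q$ and $\eta^2\na^{j+1}v$. The first-order part of the system is symmetric. The terms in which it differentiates $\eta$ have a good sign, by the choice of $K$. The viscous term gives a positive multiple of $\mu\|\eta\na^{j+2}v\|_{L^2}^2$, with an error controlled by $\mu\|\na^{j+1}v\|^2_{L^2(\operatorname{supp}\eta)}$, which is integrable in time.

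In the commutators, derivatives of order greater than $j$ are multiplied by bounded functions, and those of order $j+2$ come from the viscous term and are absorbed. The other products are bounded in $L^2$ by the induction hypothesis and Sobolev's inequality. Gronwall's lemma proves the claim for $j+1$. Hence all spatial derivatives of $(q,v,c)$ are bounded on $\{r\le|x|\le2r\}$. If $\tau=1$, the equations also bound all time derivatives there.

{\em Step 2: The exterior.}
Let $\xi$ be smooth, with $\xi=0$ on $B_r$ and $\xi=1$ outside $B_{2r}$. Then $(\xi q,\xi v,\xi c)$ solves the original problem in $\Omega$ with additional sources supported in $\{r\le|x|\le2r\}$. By Step 1, these sources and the initial data are bounded with all derivatives, uniformly in $T$. The local theory of Appendix \ref{sec.aux} bounds all derivatives of this solution if $T$ is small.

The last assertion follows since $(\vp,u)$ vanishes for $r\le|x|\le3r$ at time $-T$ and the time derivatives are bounded by \eqref{3.phi}--\eqref{3.u}.
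\end{proof}

From now on, $0\le\chi\le1$ is a smooth cutoff that equals one on $B_{2r}$ and is supported in $B_{3r}$. We abbreviate $M=M(t_*)$.

\begin{lemma}\label{lem.low}
On $B_{3r}\times[-T,t_*]$, it holds that
\begin{equation}\label{3.low}
 Z_1\lesssim M\Theta^\delta+\Theta^{\delta_0},\qquad|Q|\lesssim\ell\Theta^{\delta_0-2},\qquad|\pa_t\vp|+\Theta\ell^{-1}|\pa_tu|\lesssim\Theta^{\delta-1}.
\end{equation}
Furthermore, let $R\ge2$, and let $M_R$ be defined like $M$, but with the supremum restricted to $\{\Theta\le R|t|\}$. Then
\begin{equation}\label{3.far}
 M\lesssim M_R+\|a\|+R^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{3.z} and Lemma \ref{lem.out}, the function $\chi z$ on $\R^3$ satisfies
$$
 |(\tau\pa_t-\Delta+\alpha)(\chi z)|\lesssim M\Theta^{\delta-2}+\Theta^{\delta_0-2},
$$
and it vanishes initially if $\tau=1$. The right-hand side is nondecreasing in time. The gradient of the heat kernel, integrated in absolute value over time, is bounded by $C|x|^{-2}$, and so are the gradients of the elliptic kernels. Thus \eqref{a.conv} gives the bound for $Z_1$ on $B_{2r}$. On the rest of $B_{3r}$, it follows from Lemma \ref{lem.out}. The other two bounds in \eqref{3.low} follow from \eqref{3.boot}, \eqref{2.sym}, and the equations.

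Let $\Theta(x,t)>R|t|$. The quotient $\Theta(x,t)/|t|$ is nondecreasing in $t$. Let $t'$ be the first time in $[-T,t]$ at which it is at least $R$. Then $t-t'\le\Theta(x,t')/R$, so by \eqref{2.key}, $\Theta(x,\cdot)$ varies at most by a factor two on $[t',t]$. Integrating \eqref{3.low} over this interval, we find that
$$
 \Theta^{-\delta}(\Phi_0+U_0)(x,t)\lesssim\Theta^{-\delta}(\Phi_0+U_0)(x,t')+R^{-1}.
$$
Either $t'=-T$ or $\Theta(x,t')=R|t'|$. This proves \eqref{3.far}.
\end{proof}

\subsection{The weighted energy estimate}

The next lemma shows that the amplitude of the perturbation controls its derivatives.

\begin{lemma}\label{lem.en}
If $k$ is sufficiently large and $r$ is sufficiently small, then
$$
 N(t_*)\lesssim M+\|a\|+o(1).
$$
\end{lemma}

\begin{proof}
We measure pressure and viscosity by
$$
 \sigma^2=p'(\rho)\Theta^2\ell^{-2},\qquad\nu=\rho^{-1}\Theta\ell^{-2}.
$$
Since $|\vp|\le1$, the density is comparable to $\Theta^{-2}$. Hence $\sigma$ is comparable to $\Theta^{\delta_0}$, and $\nu+\kappa\Theta\le C\sigma^2$. We use the energy density and the weights
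$$
 \mathcal E=\Phi_k^2+U_{k+1}^2+\sigma^2\Phi_{k+1}^2,\qquad G=\Theta^{-2\delta}\frac{\theta\Theta}{\theta^2+\Theta^2},
$$
where $\theta>0$ is arbitrary, and we integrate against $\chi^2G\,d\omega$. By Lemma \ref{lem.out}, every term in which a derivative falls on $\chi$ is $O(1)$, uniformly in $\theta$. The constants $C$ and $C_k$ below do not depend on $r$ or $\theta$.

{\em Step 1: Transport terms.}
Assumption \eqref{3.boot} and \eqref{2.key} give
$$
 |D_t\Theta+1|\le C\Theta^\delta,\qquad|\na v-\na\bar v|\le\Theta^{\delta-1},\qquad|D_t\sigma|\le C\sigma/\Theta .
$$
We apply $\na^k$ and $\na^{k+1}$ to \eqref{3.phi} and $\na^{k+1}$ to \eqref{3.u}. Each resulting product contains at most $k+3$ derivatives of the perturbation. Since $k\ge7$, at most one factor has more than $k-2$ derivatives, and the others are bounded by \eqref{3.boot}.

We now repeat the proof of \eqref{2.damp} for the three parts of $\mathcal E$. The quadratic terms in \eqref{3.phi}--\eqref{3.u} carry an extra factor $\Theta^\delta$. In the equation for $\sigma\Phi_{k+1}$, the terms containing $\Phi_k$ or $U_{k+1}$ carry the factor $\sigma\le C\Theta^\delta$. We obtain
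\begin{equation}\label{3.DE}
\begin{aligned}
 D_t\mathcal E&\le\Theta^{-1}\Big(-\Big(\frac kn-C-C_k\Theta^\delta\Big)\mathcal E+Z_{k+2}^2+C_kR_k^2\Big)\\
 &\phantom{xx}+2\Theta^2\ell^{2k}\big(\na^{k+1}u\cdot\na^{k+1}Q-p'(\rho)\na^{k+1}\vp\cdot\na^{k+1}\diver u\big).
\end{aligned}
\end{equation}
Inequality \eqref{2.weight} remains true with $D_t$ in place of $\bar D_t$.

{\em Step 2: Pressure and viscosity.}
By the product rule,
\begin{align*}
 \na^{k+1}Q&=-p'(\rho)\na^{k+1}\na\vp+\rho^{-1}L\na^{k+1}u+Q',\\
 \Theta^2\ell^k|Q'|&\le C_k\sigma^2(1+R_k+\Phi_k+\Phi_{k+1}+U_{k+1})+C_k\mu\nu U_{k+2}.
\end{align*}
The two terms in \eqref{3.DE} with $k+2$ derivatives and the coefficient $p'(\rho)$ add up to
$$
 -2p'(\rho)\Theta^2\ell^{2k}\diver\big(\na^{k+1}\vp\cdot\na^{k+1}u\big),
$$
where the dot contracts the $k+1$ derivative indices. After an integration by parts, this contributes at most $C_k\Theta^{-1}\sigma^2\Phi_{k+1}U_{k+1}\le C_k\Theta^{-1}\sigma\mathcal E$. After an integration by parts in the viscous term, and since $\lambda+\mu\ge0$, that term contributes at most
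$$
 \Theta^{-1}\mu\nu\big(-2U_{k+2}^2+C_kU_{k+2}U_{k+1}\big).
$$
Finally, $Q'$ contributes at most $2\Theta^{-1}U_{k+1}\Theta^2\ell^k|Q'|$. The terms containing $U_{k+2}$ are absorbed by Young's inequality. Altogether, the second line of \eqref{3.DE} may be replaced under the integral by
$$
 \Theta^{-1}\big((C+C_k\Theta^\delta)\mathcal E+C_kR_k^2+C_k\Theta^{2\delta_0}\big).
$$

{\em Step 3: The signal.}
We use \eqref{2.sig} with $j=k$, with $\chi^2G$ in place of $G$, and with $b=\bar\rho(e^\vp-1)+f-\alpha z$, which satisfies
$$
 \Theta^2\ell^k|\na^kb|\le C\Phi_k+C_k(R_k+\Theta^{\delta_0}).
$$
Adding twice this inequality to the result of Steps 1 and 2, we arrive at
\begin{align*}
 \frac d{dt}&\int\chi^2G\Big(\mathcal E+\frac{2\tau\ell^2}{\Theta}Z_{k+1}^2\Big)d\omega
 +\int\frac{\chi^2G}\Theta\Big(\Big(\frac kn-C-C_k\Theta^\delta\Big)\mathcal E+Z_{k+2}^2\Big)d\omega\\
 &\le C_k\int\frac{\chi^2G}\Theta\big(R_k^2+\Theta^{2\delta_0}\big)d\omega+O(1).
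\end{align*}
We fix $k\ge k_0+5$ with $k/n\ge C+2$. Then we take $r$ and $T$ so small that $C_k\Theta^\delta\le1$ on $B_{3r}\times[-T,0)$.

{\em Step 4: Conclusion.}
The interpolation inequality \eqref{a.int} allows us to absorb $R_k^2$ into the left-hand side, at the cost of a multiple of $\Phi_0^2+U_0^2+Z_1^2$. By Lemma \ref{lem.low}, this sum is $\lesssim M^2\Theta^{2\delta}+\Theta^{2\delta_0}$. At time $-T$, the energy is $\lesssim\|a\|^2$, because $\mathcal V$ is finite-dimensional and $\tau z=0$. We integrate in time and use \eqref{a.scale}:
$$
 \int\chi^2G\,\mathcal E\,d\omega\lesssim\|a\|^2+M^2+T^{2(\delta_0-\delta)}+T\quad\mbox{for }-T\le t\le t_*,
$$
uniformly in $\theta$.

Given $x\in B_r$ and $t\le t_*$, we choose $\theta=\Theta(x,t)$. On the ball around $x$ whose radius is a small fixed multiple of $\ell(x,t)$, we have $\chi=1$, and $G$ is comparable to $\theta^{-2\delta}$. There, $\vp$ and $u$ are controlled by $M$, and their derivatives of order $k$ and $k+1$, respectively, are controlled in $L^2$. Sobolev's inequality on the rescaled ball gives
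$$
 \sum_{j\le k-2}(\Phi_j+U_j)(x,t)\lesssim(M+\|a\|+o(1))\,\Theta(x,t)^\delta .
$$
For $r\le|x|\le3r$, this estimate follows from Lemma \ref{lem.out}.
\end{proof}

\subsection{Comparison with the linearized flow}

We define the rescaled perturbation
$$
 W(t)=|t|^{-\delta}\mathcal R_{|t|}(\chi\vp,\chi u)(t)\in H .
$$
Then $W(-T)=a$.

\begin{lemma}\label{lem.step}
Let $\eps>0$. If $T$ is sufficiently small, then
$$
 \|W(st)-A(s)W(t)\|\le\eps\quad\mbox{whenever }\tfrac12\le s\le1\mbox{ and }-T\le t\le st\le t_* .
$$
\end{lemma}

\begin{proof}
Otherwise, there are solutions satisfying \eqref{3.boot} with $T_i\to0$, times $-h_i\in[-T_i,0)$, and numbers $s_i\to s$ for which the inequality fails. For $-1\le t\le-s_i$, we set
$$
 w_i(t)=h_i^{-\delta}\mathcal R_{h_i}(\chi\vp,\chi u)(h_it),\qquad z_i(x,t)=h_i^{2-2\beta-\delta}z(h_i^\beta x,h_it).
$$
We extend $w_i$ as a constant to later times. By scale invariance and \eqref{3.boot}, the functions $w_i=(\vp_i,u_i)$ satisfy $\Phi_j+U_j\lesssim\Theta^\delta$ on $\R^3$ for $j\le k-2$. Since $k-2\ge k_0+3$ and $\int\Theta^{2\delta-2}d\omega<\infty$, they take values in a fixed compact subset of $H$. By \eqref{3.low}, their time derivatives are locally bounded, and $|\na z_i|\lesssim\ell\Theta^{\delta-2}$. Thus, along a subsequence, $w_i\to w=(\vp,u)$ in $C^0([-1,-\frac12];H)$, and $\na z_i$ converges locally weakly-$*$ to a field $Y$ on $\R^3\times(-1,-s)$ with $|Y|\lesssim\ell\Theta^{\delta-2}$.

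On each compact set, the rescaled cutoff equals one for large $i$. In the rescaled equations \eqref{3.phi}--\eqref{3.u}, the quadratic terms are $O(h_i^\delta)$ there, and the term $Q$ is $O(h_i^{\delta_0-\delta})$. Equation \eqref{3.z} becomes
$$
 \tau h_i^{2\beta-1}\pa_tz_i-\Delta z_i+\alpha h_i^{2\beta}z_i=\bar\rho\,h_i^{-\delta}\big(e^{h_i^\delta\vp_i}-1\big)+O(h_i^{\delta_0-\delta}).
$$
We take its gradient and pass to the limit in the sense of distributions. Since $\beta>1/2$, this gives $-\Delta Y=\na(\bar\rho\vp)$. Both $Y$ and $\na\Gamma*(\bar\rho\vp)$ vanish at infinity, so they coincide by Liouville's theorem. Hence $w$ solves the linearized system on $[-1,-s]$, and $w(-s)=P(-s)w(-1)$. By the strong continuity of $P$ and $\mathcal R_s$,
$$
 W(-s_ih_i)-A(s_i)W(-h_i)=s_i^{-\delta}\mathcal R_{s_i}\big(w_i(-s_i)-P(-s_i)w_i(-1)\big)\to0\quad\mbox{in }H,
$$
which is a contradiction.
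\end{proof}

\subsection{End of the proof}\label{sec.end}

Let $\eps>0$ be small and let $T$ be as in Lemma \ref{lem.step}. Set $t_j=-2^{-j}T$ and
$$
 F_j(a)=W(t_{j+1})-AW(t_j),\quad j\ge0,
$$
whenever the solution with parameter $a$ exists up to $t_{j+1}$.

{\em Step 1: Choice of $a$.}
If $N\le1$ up to some negative time, then $q$ and $v$ are bounded in $C^4(\overline\Omega)$ up to that time by Lemma \ref{lem.out}, and the solution can be continued. Thus a solution can break down before $t=0$ only after $N$ has exceeded one.

Let $\zeta:[0,\infty)\to[0,1]$ be continuous, with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. We set $\widetilde F_j(a)=\zeta(N(t_{j+1}))F_j(a)$ if the solution exists up to $t_{j+1}$, and $\widetilde F_j(a)=0$ otherwise. This function is continuous in $a$. In the first case, this follows from the continuous dependence on the data. In the second case, $N$ exceeds one before $t_{j+1}$, so $\widetilde F_j$ vanishes near $a$. Lemma \ref{lem.step} shows that $\|\widetilde F_j(a)\|\le\eps$. By \eqref{2.hyp}, the map
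$$
 a\mapsto-(\Pi|_{\mathcal V})^{-1}\sum_{j\ge0}A^{-j-1}\Pi\widetilde F_j(a)
$$
is continuous, and it sends the unit ball of $\mathcal V$ into a ball of radius $O(\eps)$. For small $\eps$, Brouwer's theorem provides a fixed point $a$, and $\|a\|\lesssim\eps$. If $\Pi=0$, we simply take $a=0$.

{\em Step 2: Closing the bootstrap.}
For this $a$, we have $N(-T)\lesssim\eps$. Suppose that $N$ reaches the value $\frac12$ at a first time $t_*<0$. If $t_j\le t_*$, then $F_i=\widetilde F_i$ for $i<j$. Hence $W(t_j)=A^ja+\sum_{i<j}A^{j-1-i}\widetilde F_i$, and the fixed-point equation gives
\begin{align*}
 \Pi W(t_j)&=-\sum_{i\ge j}A^{j-1-i}\Pi\widetilde F_i,\\
 (1-\Pi)W(t_j)&=A^j(1-\Pi)a+\sum_{i<j}A^{j-1-i}(1-\Pi)\widetilde F_i .
\end{align*}
By \eqref{2.hyp}, $\|W(t_j)\|\lesssim\eps$. Lemma \ref{lem.step} extends this bound to all $t\le t_*$.

The region $\{\Theta\le R|t|\}$ is a fixed ball in the rescaled variable, and it lies in $\{\chi=1\}$ for small $T$. Sobolev's inequality therefore gives $M_R\le C(R)\eps$, where $C(R)$ is independent of $\eps$ and $T$. We infer from \eqref{3.far} and Lemma \ref{lem.en} that
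$$
 \tfrac12=N(t_*)\lesssim C(R)\eps+\eps+R^{-1}+o(1).
$$
Choosing first $R$ large, then $\eps$ small, and then $T$ small, we reach a contradiction.

Consequently, the solution exists on $[-T,0)$ and satisfies $N<\frac12$, which contains \eqref{1.asymp}. The exterior bounds are those of Lemma \ref{lem.out}. For $x\ne0$, the limit $\rho(x,0)$ exists by \eqref{3.low}. The asymptotic formulas follow from $\bar\rho(0,t)=2/(3t^2)$ and $\bar\rho(x,0)=2|x|^{-2/\beta}/(4n+3)$. This proves Theorem \ref{thm.col}. \qed

\begin{remark}[Several blow-up points]\rm
The collapse can be made to occur simultaneously at any finite set of points. We insert the profile near each point, let $N$ be the maximum over the corresponding balls, and let $\xi$ in Lemma \ref{lem.out} vanish near all of them. Lemmas \ref{lem.low}--\ref{lem.step} use only the equations in one ball and Lemma \ref{lem.out}, so they are unchanged. Brouwer's theorem is applied in a product of copies of $\mathcal V$.
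\end{remark}

\begin{remark}[What remains open]\rm
The data of Theorem \ref{thm.col} are tuned by finitely many parameters, and we do not claim that they fill an open set. The method says nothing about $\gamma=4/3$, where \eqref{1.beta} fails, or about a continuation beyond $T$ in a class with infinite internal energy.
\end{remark}

\section{Nonexistence of global weak solutions}\label{sec.non}

We return to the time interval $(0,T)$. Let $(\hat\rho,\hat v,\hat c)$ be the solution of Theorem \ref{thm.col}, and suppose that $(\rho,v,c)$ is a finite energy weak solution on $(0,T)$ with the same data. We show that $\rho=\hat\rho$ on $(0,T')$ for each $T'<T$. We use the relative energy of \cite{HuJu23}, whose coercivity needs another argument because $\gamma<4/3$. Set $u=v-\hat v$, $z=c-\hat c$, and
$$
 \mathcal H=\int_\Omega\Big(\frac12\rho|u|^2+\psi(\rho|\hat\rho)+\frac12(|\na z|^2+z^2)\Big)dx,
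$$
where $\psi(\rho|\hat\rho)=\psi(\rho)-\psi(\hat\rho)-\psi'(\hat\rho)(\rho-\hat\rho)$. In this section, the constants may depend on both solutions and on $T'$.

{\em Step 1: Relative energy inequality.}
The difference
$$
 I=\Big(\frac12\|c\|_{H^1}^2-\int_\Omega\rho c\,dx\Big)-\Big(\frac12\|z\|_{H^1}^2-\int_\Omega(\rho-\hat\rho)z\,dx\Big)
$$
is affine in $(\rho,c)$ with smooth coefficients. Testing \eqref{1.mass} with $\hat c$ and \eqref{1.chem} with $\pa_t\hat c$, and using the equations for the smooth solution, we find that
$$
 \frac{dI}{dt}+\|\pa_tc\|_{L^2}^2-\|\pa_tz\|_{L^2}^2=-\int_\Omega(\rho v\cdot\na\hat c+\hat\rho\hat v\cdot\na z)dx .
$$
Expanding the quadratic form $F$ and using \eqref{1.chem} for both solutions gives
$$
 F(c;\hat v)=\int_\Omega(\rho\na\hat c+\hat\rho\na z)\cdot\hat v\,dx+F(z;\hat v).
$$
Now we subtract from the energy inequality the momentum equation tested with $\hat v$, and we add the mass equation tested with $\frac12|\hat v|^2-\psi'(\hat\rho)$. By the two identities above, the chemotactic terms on the right-hand side reduce to $\int_\Omega\rho\na\hat c\cdot u\,dx-F(z;\hat v)$. The first is the work of a smooth external force, so the computation of \cite{FJN12} applies. It yields, for a.e.\ $t$,
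\begin{align*}
 \mathcal H(t)&+\int_0^t\big(\mu\|\na u\|_{L^2}^2+\|\pa_sz\|_{L^2}^2\big)ds\le\int_\Omega(\rho-\hat\rho)(t)z(t)\,dx-\int_0^tF(z;\hat v)ds\\
 &-\int_0^t\!\!\int_\Omega\Big(\rho u\otimes u:\na\hat v+(\gamma-1)\psi(\rho|\hat\rho)\diver\hat v+\frac{\rho-\hat\rho}{\hat\rho}L\hat v\cdot u\Big)dxds .
\end{align*}

Let $K=2\sup\hat\rho$, the supremum being taken up to time $T'$. Then $|\rho-\hat\rho|^2\le C\psi(\rho|\hat\rho)$ on $\{\rho\le K\}$, and $\rho+\rho^\gamma\le C\psi(\rho|\hat\rho)$ on $\{\rho>K\}$. By the Poincar\'e and Cauchy--Schwarz inequalities,
$$
 \int_\Omega|\rho-\hat\rho||u|dx\le C\mathcal H^{1/2}\|\na u\|_{L^2}+C\mathcal H .
$$
Moreover, $|F(z;\hat v)|\le\|\pa_tz\|_{L^2}^2+C\mathcal H$. We conclude that
\begin{equation}\label{4.H}
 \mathcal H(t)\le\int_\Omega(\rho-\hat\rho)(t)z(t)\,dx+C\int_0^t\mathcal H\,ds .
\end{equation}

{\em Step 2: The attraction term.}
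Since $\mathcal H$ is bounded and $\gamma<2$, we have $\|\rho-\hat\rho\|_{L^\gamma}\le C\mathcal H^{1/2}$, and hence $\|\rho v-\hat\rho\hat v\|_{L^1}\le C\mathcal H^{1/2}$. The conjugate exponent $\gamma'$ is smaller than $6$, so $H^1(\Omega)$ embeds compactly into $L^{\gamma'}(\Omega)$. Given $\eps>0$, the projection $J$ onto sufficiently many Neumann eigenfunctions therefore satisfies
$$
 \|z-Jz\|_{L^{\gamma'}}\le\eps\|z\|_{H^1},\qquad\|\na Jz\|_{L^\infty}\le C_\eps\|z\|_{H^1}.
$$
Testing the difference of the mass equations with the fixed function $Jz(t)$, we obtain
\begin{align*}
 \int_\Omega(\rho-\hat\rho)(t)z(t)\,dx&\le C\eps\mathcal H(t)+\int_0^t\!\!\int_\Omega(\rho v-\hat\rho\hat v)(s)\cdot\na Jz(t)\,dxds\\
 &\le\Big(C\eps+\frac14\Big)\mathcal H(t)+C_\eps\int_0^t\mathcal H\,ds .
\end{align*}
For small $\eps$, inequality \eqref{4.H} and Gronwall's lemma give $\mathcal H=0$.

{\em Step 3: End of the proof.}
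We have shown that $\rho=\hat\rho$ on $(0,T)$. By \eqref{1.asymp}, $\hat\rho$ is comparable to $(T-t)^{-2}$ on the ball of radius $(T-t)^\beta$ around $x_0$. Hence $\int_\Omega\hat\rho^\gamma dx$ is bounded from below by a positive multiple of $(T-t)^{3\beta-2\gamma}$. As $\gamma>6/5$, we have $3\beta<6-3\gamma<2\gamma$, so this integral tends to infinity. This contradicts $\rho\in L^\infty(0,T;L^\gamma(\Omega))$ and proves Theorem \ref{thm.non}. \qed

\appendix
\section{Auxiliary results}\label{sec.aux}

\subsection*{Local theory}
We use the classical theory of smooth solutions without vacuum; see \cite{Tan77,Val83,MaNi83} for bounded domains and \cite{VoHu72} for symmetric hyperbolic--parabolic systems. The coupling with \eqref{1.chem} is of lower order and does not affect these results. Write the system in the unknowns $(q,v,c)$ with $q=\log\rho$, and allow smooth sources that vanish near $\pa\Omega$. Then, in both settings, the following statements hold.
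\begin{itemize}
\item Admissible data generate a unique maximal smooth solution, which depends continuously on the data in $C^\infty$ on compact time intervals.
\item The solution exists on a time interval whose length is bounded from below in terms of finitely many norms of the data and the sources. On this interval, each of its derivatives is bounded in terms of finitely many such norms. On the torus, only spatial derivatives of the sources are needed to bound spatial derivatives of the solution.
\item The solution can be continued as long as $\|q\|_{C^4}+\|v\|_{C^4}$ stays bounded.
\end{itemize}

\subsection*{Weighted inequalities}

\begin{lemma}
Let $t<0$, $\theta>0$, $\eps>0$, and let $G$ be a weight.

{\rm(i)} If $\beta<b<3\beta$, then
\begin{equation}\label{a.conv}
 \int_{\R^3}\frac{\Theta(y,t)^{-b}}{|x-y|^2}dy\le C(b)\,\ell(x,t)\,\Theta(x,t)^{-b}.
\end{equation}

{\rm(ii)} If $b>0$, then
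\begin{equation}\label{a.scale}
 \int_{\R^3}\Theta^{-b}d\omega=C(b)|t|^{-b},\qquad\int_{-\infty}^0\int_{\R^3}\frac{\theta}{\theta^2+\Theta^2}\,d\omega dt\le C .
\end{equation}

{\rm(iii)} For smooth compactly supported $(\vp,u,z)$,
\begin{equation}\label{a.int}
 \int\frac G\Theta R_k^2d\omega\le\int\frac G\Theta\Big(\eps(\Phi_k^2+U_{k+1}^2+Z_{k+2}^2)+C_{k,\eps}(\Phi_0^2+U_0^2+Z_1^2)\Big)d\omega .
\end{equation}
The same holds for $\chi^2G$ in place of $G$, up to terms supported where $\na\chi\ne0$.
\end{lemma}

\begin{proof}
(i) The function $\Theta^{-b}$ is comparable to $(|y|+|t|^\beta)^{-b/\beta}$, and $1<b/\beta<3$. We split the integral into the regions $|y|\le|x|/2$, $|x|/2<|y|<2\ell(x,t)+2|x|$, and the rest. Each part is bounded by $C(b)\ell^{1-b/\beta}$.

(ii) The first formula follows by scaling. Also by scaling, the integral of $\Theta^{-1}d\omega dt$ over $\{2^i\le\Theta<2^{i+1}\}$ is finite and independent of $i$. The second formula follows since $\sum_{i\in\mathbb Z}2^i\theta/(\theta^2+4^i)\le C$.

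(iii) If $g>0$ and $|\na g|\le Cg/\ell$, an integration by parts gives, for $j\ge1$,
$$
 \int g\ell^{2j}|\na^jf|^2dx\le\eps\int g\ell^{2j+2}|\na^{j+1}f|^2dx+C_{j,\eps}\int g\ell^{2j-2}|\na^{j-1}f|^2dx .
$$
We iterate this inequality for $f=\vp$, $f=u$, and $f=\na z$.
\end{proof}

\end{document}
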